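# An asymptotic closing lemma, and dense basins of attraction for generic surface diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any point of a closed manifold can be placed in the stable manifold of a hyperbolic periodic orbit by a $C^1$-small perturbation. Hence the stable manifolds of the periodic orbits of a $C^1$-generic diffeomorphism are dense, as conjectured by Bonatti. We also prove that the basins of the hyperbolic attractors of a $C^1$-generic surface diffeomorphism form an open and dense set, with no assumption on the number of sinks.

## 1. Introduction

Let $M$ be a closed Riemannian manifold of dimension $d$. The closing lemma creates periodic orbits near $\omega(x)$, but it does not make $x$ converge to them. This is the obstacle in two open problems.

**Asymptotic closing.** Can every point be put in the stable manifold of a hyperbolic periodic orbit by a $C^1$-small perturbation? This is the first part of Question 4.12 in Crovisier's monograph [C]. A positive answer implies Bonatti's conjecture that the stable manifolds of periodic orbits are generically dense [Y, Conjecture 1].

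The conjecture was known when all quasi-attractors are homoclinic classes [MP, BC], a condition that fails on locally generic sets when $d\ge3$ [BD]. The best result we know is that of J. Yang [Y], who proved the conjecture far from homoclinic tangencies.

**Thom's problem.** Do the basins of the attractors of a $C^1$-generic diffeomorphism form a dense set? See [PP, Problem 26] and [BDV, Problem 10.35]. Bonatti, Li and Yang [BLY] showed that the answer is no when $d\ge3$.

On surfaces, Araujo [A] gave a positive answer when there are finitely many sinks; see also Potrie [Po] and Arbieto and Morales [AM]. Without that hypothesis, it was known that generic points converge to quasi-attractors [MP, BC].

We settle the first problem in every dimension, and the second in the remaining dimension two.

**Theorem A.** *Let $f\in\mathrm{Diff}^1(M)$ and $x\in M$. Every neighborhood $\mathcal U$ of $f$ contains a diffeomorphism $h$ with a hyperbolic periodic orbit $P$ such that $x\in W^s_h(P)$. Consequently, for a $C^1$-generic diffeomorphism, the union of the stable manifolds of the hyperbolic periodic orbits is dense in $M$.*

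**Theorem B.** *For every neighborhood $\mathcal U$ of $f\in\mathrm{Diff}^1(M)$ there is $\varepsilon>0$ with the following property. Suppose that $\omega(x)$ carries a non-atomic ergodic measure $\mu$ with $\int\log|\det Df|\,d\mu<\varepsilon$, whose support has no dominated splitting. Then $x$ is in the basin of a sink of some $h\in\mathcal U$.*

**Theorem C.** *For a $C^1$-generic diffeomorphism of a closed surface, the union of the basins of the hyperbolic attractors, sinks included, is open and dense.*

We do not treat the Hausdorff-approximation refinement in [C, Question 4.12], or the Lebesgue measure of the basins.

**Method.** We start from the mechanism of [AM], which goes back to Mañé and Araujo. A quasi-attractor carries a measure that does not expand area. Closing it gives a dissipative periodic orbit, which can be made a sink if domination fails. This produces *some* sink, which gives no information if there are already infinitely many. We make the new orbit attract a *prescribed* point, in three steps.

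1. We close an orbit by a perturbation supported in balls much smaller than the distances between the points of the orbit. The orbit of $x$ must enter one of these balls.
2. We steer its displacement from the periodic orbit into a direction that contracts faster than the other points of the periodic orbit can approach.
3. We turn the resulting pseudo-orbit into an orbit by the connecting lemma.

## 2. Conventions and quoted results

Fix $f$, and fix $\Gamma\ge2$ such that $\|Dg^{\pm1}\|\le\Gamma$ for all diffeomorphisms $g$ considered. Write $m(A)=\|A^{-1}\|^{-1}$, $b\oplus v=\exp_bv$ and $y\ominus b=\exp_b^{-1}y$.

An invariant splitting $E\oplus F$ into nonzero bundles is *$\ell$-dominated* if $\|Df^\ell|E\|\le\frac12m(Df^\ell|F)$. We use the standard uniqueness, closedness and persistence properties of such splittings [BDV, Appendix B]. We also use two elementary facts.

**(E1)** For fixed $t\in\mathbb Z$, we have $\operatorname{dist}(g^t(b\oplus v),\,g^tb\oplus Dg^tv)=o(|v|)$, uniformly in $b$, as $v\to0$ and $g\to f$.

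**(E2)** If $r,\delta$ are small and $\operatorname{dist}(y,y')\le\delta r$, some diffeomorphism supported in $B(y,r)$ and $O(\delta)$-close to the identity in $C^1$ sends $y'$ to $y$.

Besides Pugh's closing lemma and the Kupka–Smale theorem, we quote the following results. Two more are stated in Section 7.

**Franks' lemma** [F]. Given $\mathcal U\ni f$, there are $\mathcal U'\ni f$ and $\theta>0$ with the following property. Any $\theta$-perturbation of $Dg$ along a periodic orbit $P$ of $g\in\mathcal U'$ is realized by some $h\in\mathcal U$ that equals $g$ on $P$ and outside a prescribed neighborhood of $P$.

**Uniform connecting lemma** [H, W1]. Given $\mathcal U\ni f$, there are a neighborhood $\mathcal U'\subset\mathcal U$ of $f$ and constants $L\ge1$, $\xi>1$, $r_0>0$ with the following property. Let $g\in\mathcal U'$ and $r\le r_0$. Suppose the sets $g^k(B(z,\xi r))$, $0\le k\le L$, are disjoint, with union $\Delta$. Let $p,q\notin\Delta$, and suppose that the forward orbit of $p$ and the backward orbit of $q$ meet $B(z,r)$. Then $q$ is on the forward orbit of $p$ for some $h\in\mathcal U$ equal to $g$ off $\Delta$.

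**Liao's selecting lemma** (a special case; see [W2] and [Wa, Lemma 2.23]). Let $K$ be a minimal set with an $\ell$-dominated splitting $E\oplus F$. Put $\Pi_k(y)=\prod_{i<k}\|Df^\ell|E_{f^{i\ell}y}\|$. Suppose there are $y,y'\in K$ and $\lambda<1$ with $\Pi_k(y)\ge1$ and $\Pi_k(y')\le\lambda^k$ for all $k\ge1$. Then $K$ meets a homoclinic class.

By compactness, $y$ exists if $E$ is not uniformly contracted. By the ergodic theorem and Pliss' lemma, $y'$ exists for large $\ell$ if some ergodic measure has only negative exponents in $E$.

**Mixing of exponents** [BGV, BB]. Given $\theta>0$, there are $\ell_0,n_0$ with the following property. If a periodic orbit has period at least $n_0$ and no $\ell_0$-dominated splitting, then some $\theta$-perturbation of the derivative along it has all eigenvalues at the period of equal modulus. The modulus of the determinant at the period is unchanged.

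## 3. Three linear lemmas

Let $A_t$ be a sequence of composable isomorphisms of Euclidean spaces with $\|A_t^{\pm1}\|\le\Gamma$, and let $0<\theta\le1/(2\Gamma)$. We write $A^n$ for a product of $n$ consecutive maps. A *$\theta$-solution* is a sequence of nonzero vectors with
$$|w_{t+1}-A_tw_t|\le\theta|w_t|.$$
It satisfies $(2\Gamma)^{-1}\le|w_{t+1}|/|w_t|\le2\Gamma$.

A vector $w$ *$\theta$-steers to a subspace $F$ in time $T$* if every line of $F$ contains the endpoint $w_T$ of a $\theta$-solution with $w_0=w$.

The first lemma is a form of Millionshchikov's rotation method [Mi].

**Lemma 1.** *There are $\gamma>0$ and $T_0$, depending only on $\theta$ and $\Gamma$, with $e^{\gamma T_0}\ge8$ and the following property. For $T\ge T_0$, every $w_T\ne0$ is the endpoint of a $\theta$-solution with $|w_T|\le e^{-\gamma T}m(A^T)|w_0|$.*

*Proof.* Put $\eta=\theta/(2\Gamma)$. Let $u$ be a unit vector most expanded by $(A^T)^{-1}$. For one choice of sign, $z=w_T\pm\eta|w_T|u$ satisfies $|(A^T)^{-1}z|\ge\eta|w_T|/m(A^T)$.

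Set $w_t=(1+\eta)^{T-1-t}A^t(A^T)^{-1}z$ for $t<T$. Each step has error at most $2\eta\Gamma|w_t|$, and $|w_0|\ge\eta(1+\eta)^{T-1}|w_T|/m(A^T)$. Take $\gamma=\frac12\log(1+\eta)$ and $T_0$ large. ∎

The next lemma is an analogue of Selgrade's theorem [S] with no jumps in the base.

**Lemma 2.** *Let $y\in K=\omega(y)$. Let $F$ be a continuous invariant subbundle over $K$ with no dominated splitting. For every $\theta$ and all large $T$, every nonzero $v\in F_y$ $\theta$-steers to $F_{f^Ty}$ in time $T$.*

*Proof.* The conclusion for one vector persists for larger $T$. After doubling $\theta$, it also holds for nearby vectors. By compactness it suffices to treat one $v$.

Put $A_t=Df|F_{f^ty}$. Let $S_t$ consist of all multiples of time-$t$ endpoints of $\theta$-solutions in $F$ starting at $v$. Suppose that $S_t\ne F_{f^ty}$ for all $t$.

Since $A_tS_t\subset S_{t+1}$, the largest dimension of a subspace of $S_t$ is nondecreasing. It equals some $i$ for all $t\ge t_0$, with $1\le i<\dim F$. Choose $i$-dimensional subspaces $H_t\subset S_t$ with $A_tH_t=H_{t+1}$. With $\eta=\theta/\Gamma$ and $t>t_0$, the definitions give:

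- (a) if $w\in S_t$ and $|z-w|\le\eta|w|$, then $A_tz\in S_{t+1}$;
- (b) if $h\in H_t$ and $|e|\le\eta|h|$, then $h+e\in S_t$.

Let $B_t$ equal $A_t$ on $H_t$ and $(1+\eta)A_t$ on $H_t^\perp$. By (a), $B_tS_t\subset S_{t+1}$. Fix $n$ with $(1+\eta)^n\ge2/\eta^2$. We claim that all unit vectors $u\in H_t$ and $e\perp H_t$ satisfy
$$|A^nu|\ge2\operatorname{dist}(A^ne,H_{t+n}).\tag{1}$$

Suppose (1) fails, and let $h\in H_t$. For one sign, $|h\pm u/\eta|\ge1/\eta$. By (b), $w=B^n(h\pm u/\eta+e)\in S_{t+n}$. Moreover,
$$|w|\ge(1+\eta)^n\operatorname{dist}(A^ne,H_{t+n})\ge|A^nu|/\eta^2.$$
Hence $|w-B^n(h+e)|\le\eta|w|$. By (a), $S_{t+n+1}$ contains $A_{t+n}B^n(H_t\oplus\mathbb Re)$. This contradicts the maximality of $i$ and proves (1).

Taking limits, we obtain an invariant family $H$ satisfying (1) along the full orbit of each point of $K$. On $H\oplus H^\perp$, the successive maps $Df^n$ have the form $\begin{pmatrix}a_k&c_k\\0&d_k\end{pmatrix}$ with $\|a_k^{-1}\|\|d_k\|\le\frac12$. The graph of
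$$-\sum_{k\ge0}(a_k\cdots a_0)^{-1}c_k\,d_{k-1}\cdots d_0$$
is an invariant complement of $H$. It has uniformly bounded slope and is uniformly dominated by $H$. By uniqueness and closedness, these splittings form a dominated splitting of $F$, a contradiction. ∎

The third lemma is Pugh's algebraic lemma [PR]. We prove the form we need.

**Lemma 3.** *Let $D_t:E\to E_t$ be isomorphisms of Euclidean spaces, $I$ an infinite set of positive integers, and $\delta>0$. There are $N\in I$, a Euclidean norm $\|\cdot\|$ on $E$, and an orthogonal decomposition with projections $\pi_j$, with the following property. Put $\rho_t=\min_{\|v\|=1}|D_tv|$. For each $w\in E$ there are $w=v_0,v_1,\dots,v_N=0$ such that:*

- *$|D_t(v_t-v_{t-1})|\le\delta\rho_t\|w\|$, and $v_t=v_{t-1}$ for $t\notin I$;*
- *each $v_t$ is within $\|\cdot\|$-distance $\delta\|w\|$ of the box $\{\sum s_j\pi_jw:0\le s_j\le1\}$.*

*Proof.* Let $B_t=(D_t^{-1})^*$, and identify the spaces $E_t$ isometrically. Pass to a subsequence of $I$ along which $B_t/\|B_t\|$ converges. Split off the orthogonal complement of the kernel of the limit, and repeat on the kernel. This gives an orthogonal sum $E=V_1\oplus\dots\oplus V_k$, numbers $a_j(t)$ with $a_j(t)/a_{j+1}(t)\to0$, and $C$ such that
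$$C^{-1}a_j(t)|v|\le|B_tv|\le a_j(t)|v|\qquad(v\in V_j).$$
By duality, $\pi_jD_t^{-1}$ has norm at most $a_j(t)$, and it has a linear right inverse on $V_j$ of norm at most $C/a_j(t)$.

Fix an integer $q\ge4C/\delta$ and a small $\epsilon>0$. Choose positive weights $\lambda_j$ and disjoint sets $I_j$ of $q$ times so that
$$\sum_{l\ne j}\lambda_la_l(t)\le\epsilon\lambda_ja_j(t)\qquad(t\in I_j).$$
This is done in the order $\lambda_1,I_1,\lambda_2,I_2,\dots$, taking each weight small and each set of times late. Let $N$ be the last time used, and put $\|v\|^2=\sum\lambda_j^2|\pi_jv|^2$. Then $\rho_t\ge1/(2\lambda_ja_j(t))$ on $I_j$.

Given $w'\in E$ and $t\in I_j$, the right inverse provides $e_t\in E$, linear in $w'$, with $\pi_je_t=\pi_jw'/q$ and
$$|D_te_t|\le\frac{C\|w'\|}{q\lambda_ja_j(t)}\le\frac\delta2\rho_t\|w'\|,\qquad\|e_t-\pi_je_t\|\le\frac{\epsilon C}{q}\|w'\|.$$
Put $e_t=0$ at all other times. The map $w'\mapsto\sum e_t$ is $O(\epsilon)$-close to the identity. Choose $w'$ with $\sum e_t=w$, and set $v_t=w-\sum_{s\le t}e_s$. Both conclusions hold if $\epsilon$ is small. ∎

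## 4. Capturing an orbit

For $b$ in a finite set $P$, put $\operatorname{sep}(b)=\operatorname{dist}(b,P\setminus\{b\})$.

**Lemma 4.** *Let $P=\{b_t:t\in\mathbb Z/n\}$ consist of distinct points, with $f(b_{t-1})=b_t$ for $t$ outside a set $\mathcal J$. Suppose that for $t\in\mathcal J$ there are small numbers $\ell_t>0$ with*
$$\ell_t\le C\operatorname{sep}(b_t),\qquad\operatorname{dist}(f(b_{t-1}),b_t)\le C\delta\ell_t.$$
*If $\delta$ is small in terms of $C$, then $P$ is a periodic orbit of some $g$ that is $O(\sqrt\delta)$-close to $f$. If also $b_t\in\omega_f(x)$ for some $t\in\mathcal J$, then the forward $g$-orbit of $x$ meets one of the balls $B(b_t,\sqrt\delta\,\ell_t)$, $t\in\mathcal J$.*

*Proof.* These balls are disjoint, and each contains one point of $P$. By (E2), take $g=\varphi\circ f$, where $\varphi$ is supported in the balls and $\varphi(f(b_{t-1}))=b_t$. If $k\ge1$ is the first time that $f^kx$ lies in a ball, then $g^kx=\varphi(f^kx)$ lies in the same ball. ∎

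For a periodic orbit $P\not\ni x$ of $g$ and $b\in P$, put
$$s(b)=\min\{\operatorname{sep}(b),\operatorname{dist}(x,P)\}.$$
Note that $s(gb)\ge s(b)/\Gamma$. We write $W^s_g(P)$ for the set of points converging to $P$.

**Lemma 5.** *Given $\mathcal U\ni f$, there are $\mathcal U_1\ni f$ and $\alpha\in(0,\frac14)$ with the following property. Let $P\not\ni x$ be a periodic orbit of $g\in\mathcal U_1$ of period greater than $1/\alpha$. Let $b\in P$ and $0<\ell=\operatorname{dist}(y,b)\le\alpha s(b)$. If $B(y,\alpha\ell)$ meets both $W^s_g(P)$ and the forward orbit of $x$, then $x\in W^s_h(P)$ for some $h\in\mathcal U$ equal to $g$ near $P$.*

*Proof.* Take $\mathcal U_1,L,\xi$ from the connecting lemma. For small $\alpha$, the closure of $B=B(y,\xi\alpha\ell)$ misses $P$, and $g^k(B)\subset B(g^kb,s(g^kb)/2)$ for $0\le k\le L$. So these sets are disjoint and miss $x$. Connect $x$ to a point far along the given orbit in $W^s_g(P)$, whose forward orbit avoids them. ∎

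**Proposition 6.** *Given $\mathcal U\ni f$, there are $\theta>0$ and $\mathcal U_0\ni f$ with the following property. Let $P=(b_t)$ be a periodic orbit of $g\in\mathcal U_0$ of period $n>1/\theta$, with $x\notin P$. Let $w_t\in T_{b_t}M$, $t\ge0$, be a $\theta$-solution for $Dg$ such that:*

1. *$b_0\oplus w_0$ is on the forward orbit of $x$;*
2. *$|w_t|\le\theta s(b_t)$ and $|w_{t+n}|\le\frac12|w_t|$ for all $t\ge0$;*
3. *$w_{t+n}=\kappa w_t$ for some scalar $\kappa$ and all large $t$.*

*Then, for some $h\in\mathcal U$, the orbit $P$ is hyperbolic and $x\in W^s_h(P)$. If some $\theta$-perturbation of $Dg$ along $P$ has spectral radius less than $1$ at the period, then $P$ can be taken to be a sink.*

*Proof.* Take $\mathcal U_1,\alpha$ from Lemma 5. Apply the connecting lemma to $\mathcal U_1$ to get $\mathcal U_2,L,\xi$. Fix $\beta>0$ with $2\xi(2\Gamma^2)^{L+1}\beta\le\alpha$. We take $\theta$ and $\mathcal U_0$ small in terms of these data. Put
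$$y_t=b_t\oplus w_t,\qquad B_t=B(y_t,\beta|w_t|),\qquad C_t=B(y_t,\alpha|w_t|).$$
By condition 2, the balls $C_t$ are pairwise disjoint and miss $P\cup\{x\}$.

*Step 1: making $W^s(P)$ meet some $B_t$.* By condition 3, a rank-one $\theta$-perturbation of each map $Dg(b_t)$ makes $(w_t)$ an exact solution for large $t$. Multiply these maps by a scalar close to $1$ to make the product hyperbolic. For large $t$, the vectors $w_t$ then lie in the stable spaces. In the sink case, use the given perturbation instead.

Realize the perturbation by Franks' lemma, away from the finite orbit from $x$ to $y_0$, and call the new map $g$ again. The local stable manifold is tangent to the stable space, so $B_t$ meets $W^s_g(P)$ for large $t$. Let $\tau\ge0$ be the least index for which $B_\tau$ meets $W^s_g(P)$.

*Step 2: removing the jumps.* By (E1), $\operatorname{dist}(g(y_{t-1}),y_t)/|w_t|$ is uniformly as small as we wish. By (E2), we may compose $g$ with diffeomorphisms supported in $B_1,\dots,B_{\tau-1}$ to get $g_1\in\mathcal U_2$ with
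$$g_1^t(y_0)=y_t\quad(t<\tau),\qquad g_1^\tau(y_0)\in B_\tau.$$
By the minimality of $\tau$, we have $W^s_g(P)\subset W^s_{g_1}(P)$. Fix $z\in B_\tau\cap W^s_{g_1}(P)$.

The $g_1$-orbit of $x$ meets some $B_i$ with $i\le\tau$, because it either reaches $y_0$ unchanged or enters a ball where we perturbed. Put $B=B(y_i,\xi\beta|w_i|)$. The choice of $\beta$ gives
$$g_1^k(B)\subset C_{i+k}\qquad(0\le k\le\min\{L+1,\tau-i\}).$$

*Step 3: connecting.* If $\tau\le i+L+1$, apply Lemma 5 to $g_1$ and $C_\tau$.

Otherwise, apply the connecting lemma with $\Delta=\bigcup_{k=0}^Lg_1^k(B)$. We get $g_2\in\mathcal U_1$ for which the orbit of $x$ contains $y_{i+L+1}$. This orbit then continues unchanged to $B_\tau$.

If the forward $g_1$-orbit of $z$ misses $\Delta$, then $z\in W^s_{g_2}(P)$, and Lemma 5 applies to $g_2$ and $C_\tau$. If it meets $\Delta$, its last visit is in $g_1^L(B)$. The next point lies in $C_{i+L+1}\cap W^s_{g_2}(P)$, and Lemma 5 applies to that ball. ∎

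From now on, $\theta$ and $\mathcal U_0$ are given by Proposition 6, and $\gamma,T_0$ by Lemma 1. For $T\ge T_0$ and a $Dg$-invariant bundle $F$ over $P$, put
$$\lambda(b)=e^{-\gamma T}m(Dg^T|F_b),\qquad\lambda_k(b)=\prod_{i=0}^{k-1}\lambda(g^{iT}b).$$

**Proposition 7.** *For each $T\ge T_0$ there is $\delta_0>0$ with the following property. Let $P\not\ni x$ be a periodic orbit of $g\in\mathcal U_0$ of period $n>1/\delta_0$. Suppose that $b\in P$ and $0\ne w\in T_bM$ satisfy:*

- *(i) $b\oplus w$ is on the forward orbit of $x$;*
- *(ii) $w$ and every nonzero vector of $F_b$ $\theta$-steer to $F_{g^Tb}$ in time $T$;*
- *(iii) $|w|\lambda_k(b)\le\delta_0\,s(g^{kT}b)$ for $0\le k\le n/T$;*
- *(iv) $\lambda_{\lfloor n/T\rfloor}(b)\le\delta_0$.*

*Then the conclusions of Proposition 6 hold.*

*Proof.* Let $q=\lfloor n/T\rfloor$. Construct a $\theta$-solution in $F$ backwards from time $n$ to time $T$. Take it exact on $[qT,n]$, and use Lemma 1 on each block $[kT,(k+1)T]$ with $1\le k<q$.

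By (ii), and after rescaling this solution, we can join $w_0=w$ to its initial vector $w_T$. By (ii) again, we can continue from $w_n\in F_b$ to a multiple $w_{n+T}=\kappa w_T$. Define $w_{t+n}=\kappa w_t$ for $t\ge T$.

For a constant $C$ depending only on $T,\Gamma,\gamma$, we have
$$|w_t|\le C|w|\lambda_{\lfloor t/T\rfloor}(b)\quad(0\le t\le n),\qquad|w_{t+n}|\le C\lambda_q(b)|w_t|\quad(0\le t\le T).$$
For small $\delta_0$, conditions (iii) and (iv) give condition 2 of Proposition 6. ∎

## 5. Proof of Theorem B

We use the selection argument of Mañé's ergodic closing lemma [M]; see also [C]. In this section, fix $\eta>0$ with $(1+3\eta)^d<\frac32$.

**Lemma 8.** *Let $\mu$ be an invariant probability and $\mu(G)>0$. For $\mu$-almost every $p\in G$ there is a chart centered at $p$ with the following property. For every norm on $\mathbb R^d$, with balls $B_r$, there are arbitrarily small $r$, points $z\in G$ and integers $n\ge1$ such that $z,f^nz\in B_r$ and $f^kz\notin B_{(1+\eta)r}$ for $0<k<n$.*

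*Proof.* Use translates of the charts of a finite atlas. By approximation, it suffices to treat a countable dense family of norms, with $3\eta$ in place of $\eta$.

By Besicovitch's differentiation theorem, for almost every $p\in G$ and each such norm, $p$ is a $\mu$-density point of $G$ and $\liminf_{r\to0}\mu(B_r)/r^d>0$. So there are arbitrarily small $r$ with
$$\mu(B_{(1+3\eta)r})\le\tfrac32\mu(B_r),\qquad\mu(G\cap B_r)>\tfrac12\mu(B_r).$$
The first return map to $B_{(1+3\eta)r}$ preserves $\mu$. It therefore cannot send almost all of $G\cap B_r$ outside $B_r$. ∎

**Constants.** Shrink $\mathcal U$ so that conjugating its elements by diffeomorphisms close to the identity keeps them in the original neighborhood. Choose $\varepsilon$ with $4\varepsilon\le\gamma$ and $3\varepsilon(\Gamma+1)\le\theta/2$. Let $\ell_0,n_0$ be the constants for mixing exponents with perturbation size $\theta/2$.

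Let $\mu$ be as in the theorem and $K=\operatorname{supp}\mu$. For large $C$, the set
$$G=\{z\in K:|\det Df^t(z)|\le Ce^{\varepsilon t}\text{ for all }t\ge0\}$$
has positive measure. Choose a non-periodic $p\in G$ as in Lemma 8, with $\omega(p)=K$. Apply Lemma 2 at $p$ with $F=TM$ and $\theta/2$, obtaining $T\ge T_0$.

There are open neighborhoods $O$ of $p$ and $\mathcal V\subset\mathcal U_0$ of $f$, and $r_1>0$, such that every $g\in\mathcal V$ satisfies:

- (a) every nonzero vector based in $O$ $\theta$-steers to the whole tangent space in time $T$;
- (b) no periodic orbit meeting $O$ has an $\ell_0$-dominated splitting;
- (c) $|\det Dg|\le e^\varepsilon|\det Df|$;
- (d) $g^T(B(b,\ell))\supset B(g^Tb,\lambda(b)\ell)$ for all $b\in M$ and $\ell\le r_1$.

For (b), a limit of counterexamples would be a dominated invariant compact set containing $p$, and hence $K$. Property (d) follows from (E1).

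Fix a small $\delta>0$. Work in the chart at $p$, and apply Lemma 3 to $D_t=Df^t(p)$ and $I=\{t\ge1:f^tp\in O\}$. Then apply Lemma 8 to the norm $\max_j\|\pi_jv\|$, obtaining $r,z,n$. We let $r\to0$. Since $p$ is not periodic, $n\to\infty$.

**Closing.** Let $w=f^nz-z$, so $\|w\|\le2\sqrt d\,r$. Let $(v_t)$ be its path from Lemma 3. Define
$$b_t=f^t(z+v_t)\quad(0\le t\le N),\qquad b_t=f^tz\quad(N\le t\le n).$$
Then $b_0=b_n$. The ball $B_r$ is a product of convex sets, so $z+v_t\in B_{(1+\eta/2)r}$ when $\delta$ is small.

Let $1\le t\le N$. For $N<t'\le n$, the point $f^{-t}b_{t'}=f^{t'-t}z$ is outside $B_{(1+\eta)r}$. The points $b_1,\dots,b_N$ tend to distinct iterates of $p$. Hence, for small $r$,
$$\operatorname{sep}(b_t)\ge\ell_t:=\eta r\rho_t/3.$$
Jumps occur only at times in $\mathcal J=I\cap[1,N]$. They have size at most $2\delta\rho_t\|w\|\le12\sqrt d\,\eta^{-1}\delta\ell_t$. Also $b_N\in K\subset\omega(x)$.

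Lemma 4 gives $g\in\mathcal V$ with periodic orbit $P=(b_t)$. It also gives $t_0\in\mathcal J$ such that the forward $g$-orbit of $x$ contains a point $y\in B(b,\sqrt\delta\,\ell_{t_0})$, where $b=b_{t_0}\in O$.

**Capturing.** Since $z\in G$, property (c) gives $|\det Dg^t(b)|\le C'e^{2\varepsilon t}$ for $0\le t\le n$, with $C'\ge1$ independent of $r$.

By (b), we can mix the exponents along $P$. Then multiply each map by $e^{-3\varepsilon}$. For large $n$, the result is a $\theta$-perturbation with spectral radius less than $1$.

Suppose that $x\in K$. As $r\to0$, the orbit $P$ passes arbitrarily close to $x$. Make $P$ a sink by Franks' lemma, and move it onto $x$ by a small conjugacy.

Now suppose that $x\notin K$. Since $m(A)\le|\det A|^{1/d}$, we have
$$\lambda_k(b)\le C'e^{-\gamma kT/2}\qquad(kT\le n).$$
This gives (iv) of Proposition 7. It also shows that $\ell_{t_0}\lambda_k(b)=O(r)$. By (d) and induction on $k$,
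$$s(g^{kT}b)\ge\ell_{t_0}\lambda_k(b)\qquad(kT\le n).$$
So (iii) holds for the vector $y\ominus b$ if $\sqrt\delta\le\delta_0$. Condition (i) holds by construction, and (ii) follows from (a). Proposition 7 proves Theorem B. ∎

## 6. Proof of Theorem A

The generic statement follows from the first one. For each set $W$ of a countable base, the diffeomorphisms for which $W$ meets the stable manifold of a hyperbolic periodic orbit form an open set. The first statement makes this set dense.

### Step 1. Reduction to a partially hyperbolic minimal set

We may assume that $f$ is Kupka–Smale. If $x\in\omega(x)$, the closing lemma and Franks' lemma make $x$ a hyperbolic periodic point. So assume $x\notin\omega(x)$.

Suppose that $\omega(x)$ contains a non-periodic point of $\overline{W^s(P)}$ for some periodic orbit $P$. The connecting lemma at that point proves the theorem. This covers the case where $\omega(x)$ properly contains a periodic orbit $P$, since it then meets $W^s(P)\setminus P$. If $\omega(x)=P$, there is nothing to prove.

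We may therefore assume that $\omega(x)$ contains an infinite minimal set $K$ that meets no homoclinic class.

Let $E_1\oplus\dots\oplus E_k$ be the finest dominated splitting over $K$, possibly with $k=1$. Let $j$ be the largest index such that every ergodic measure on $K$ has a nonpositive exponent in $E_j$. This index exists because an ergodic measure with only positive exponents is carried by a periodic source. Put
$$E^s=\bigoplus_{i<j}E_i,\qquad E^c=E_j,\qquad E^u=\bigoplus_{i>j}E_i.$$
Every ergodic measure has only negative exponents in $E^s$. Some ergodic measure has only positive exponents in $E^u$. By the selecting lemma for $f$ and $f^{-1}$, the bundle $E^s$ is uniformly contracted and $E^u$ is uniformly expanded. Either may be zero.

### Step 2. Uniform estimates near $K$

The splitting persists on invariant sets near $K$ for maps near $f$. We use $F=E^c$, and put
$$\eta=\theta/(8\Gamma),\qquad\lambda^+(b)=2\max\{1,\|Dg^T|E^c_b\|\}.$$

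There are $T\ge T_0$, $C_0\ge1$, and neighborhoods $V$ of $K$ and $\mathcal V\subset\mathcal U_0$ of $f$, such that the following hold at every point $b$ of every periodic orbit $P\subset V$ of every $g\in\mathcal V$.

- (a) Every nonzero $w$ with $|w^u|\le\eta|w|$ $\theta$-steers to $E^c$ in time $T$.
- (b) If $|w^u|>\eta|w|$ and $w$ is small, then $\operatorname{dist}(g^T(b\oplus w),g^Tb)\ge\lambda^+(b)|w|$.
- (c) $\lambda_k(b)\le C_02^{-k}$ for all $k\ge0$.
- (d) If $y\in K$ is close to $b$, then $\lambda(b)\le m(Df^T|E^c_y)$ and $\|Df^T|E^c_y\|\le\lambda^+(b)$.

The thresholds in (b) and (d) are uniform. By continuity, it suffices to check finite-time versions for $f$ on $K$ with room to spare.

For (a), Lemma 2 and compactness give a uniform time for $\theta/2$-steering within $E^c$. Suppose $|w^u|\le2\eta|w|$. In the first step, delete $w^u$ and change $w^c$ by at most $\eta|w|$ so that its norm is at least $\eta|w|$. The error is at most $3\eta\Gamma|w|<\theta|w|/2$. By domination, after boundedly many iterates the stable component is small enough to delete. Then steer within $E^c$.

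Property (b) holds for large $T$ by domination, expansion of $E^u$, and (E1). Property (d) follows from continuity.

For (c), supermultiplicativity of $m$ and the choice of $E^c$ give $\int\log m(Df^T|E^c)\,d\nu\le0$ for every $f^T$-invariant probability $\nu$ on $K$. Since $e^{-\gamma T}\le\frac18$, there is $k_1$ with $\lambda_{k_1}<2^{-k_1}$ throughout $K$. This inequality persists and implies (c).

### Step 3. Constants

Let $\delta_0$ be given by Proposition 7, and fix a small $\delta<0.1$. Below, $c$ denotes positive constants that are **independent of $\delta$ and of all later choices**.

Apply Lemma 3 to $Df^t|E^c_p$ with $\delta/2$. Its conclusion holds with $\delta$ at nearby points. By compactness there are $N$ and $C_1$ such that every $p\in K$ has a Euclidean norm on $E^c_p$, with $|v|\le\|v\|\le C_1|v|$, for which each $w^c\in E^c_p$ has a path $w^c=v_0,\dots,v_N=0$ satisfying
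$$|D_t(v_t-v_{t-1})|\le\delta\rho_t\|w^c\|,\qquad\|v_t-\tfrac12w^c\|\le0.6\|w^c\|.\tag{2}$$
Here $D_t=Df^t(p)$ and $\rho_t=\min\{|D_tv|:v\in E^c_p,\ \|v\|=1\}$ for all $t\in\mathbb Z$. Extend the path by $v_t=w^c$ for $t<0$ and $v_t=0$ for $t>N$.

Let $\tau(t)$ decrease to $0$ and bound both $\|Df^t|E^s\|$ and $\|Df^{-t}|E^u\|$ on $K$. Put $\beta(t)=2C_0C_1\Gamma^N2^{-(t-N)/T}$. Choose $N_*\ge N$ with
$$2C_1\tau(N_*)\le\tfrac14,\qquad\beta(N_*)\le1.$$
Set $S=\Gamma^{2N_*}$ and $\chi=\Gamma^{-N_*}/C_1$. Thus $\chi\le\rho_t\le\Gamma^{N_*}$ for $|t|\le N_*$. Finally choose $H>N_*+1$ with
$$2C_1S\,\tau(H-1)\le\delta\chi,\qquad\beta(H)\le\chi.$$

### Step 4. A well-separated periodic orbit

On $T_KM$, use a norm that discounts the strong directions:
$$|v|_S^2=|v^c|^2+S^{-2}(|v^s|^2+|v^u|^2).$$
Let $Y$ be an orbit segment in $K$ of length $J$. Let $r$ be the minimum of $|z\ominus z'|_S$ over distinct points of $Y$ closer than the injectivity radius.

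Let $J\to\infty$. The symbols $o$ and $O$ now refer to this limit. Then $r\to0$, and along a subsequence the minimizing pairs converge to a point $p\in K$. Work in the chart $\exp_p$, with the Euclidean norm
$$\|v\|_*^2=\|v^c\|^2+S^{-2}(|v^s|^2+|v^u|^2).$$

Start with a minimizing pair. If a third point of $Y$ is closer to one of its members than $0.9$ times the distance of the pair, in the norm $\|\cdot\|_*$, replace the pair by this closer one. The process stops, and it moves the pair by $O(r)$ in total.

We obtain $a$ and $a'=f^na$ in $Y$, with $n\to\infty$. Put $w=a'-a$ and $\sigma=\|w\|_*$. Then
$$r/2\le\sigma\le2C_1r.$$
By the parallelogram law, every other point of $Y$ is at distance at least $\sqrt{0.81-0.25}\,\sigma>0.7\sigma$ from the midpoint of $a$ and $a'$. By (2), the point $a+w^s+v_t$ is within $0.6\sigma$ of that midpoint. Hence, for points in the chart,
$$\|z-(a+w^s+v_t)\|_*\ge\sigma/10\qquad(z\in Y\setminus\{a,a'\}).\tag{3}$$

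Define an $n$-periodic sequence by
$$b_t=f^t(a+w^s+v_t)\quad(|t|<H),\qquad b_t=f^ta\quad(H\le t\le n-H).$$
We claim that for large $J$,
$$\operatorname{sep}(b_t)\ge\begin{cases}c\rho_t\sigma&\text{if }|t|\le N_*,\\ cr&\text{if }N_*<|t|<H,\\ c\chi r&\text{for all }t.\end{cases}\tag{4}$$

Two points with indices in $(-H,H)$ tend to distinct iterates of $p$. Two points with indices in $[H,n-H]$ are distinct points of $Y$, so they are at least $cr$ apart.

It remains to compare $b_t$ and $b_{t'}$ with $|t|<H\le t'\le n-H$. We may assume their distance is $O(r)$. The point $z=f^{t'-t}a$ belongs to $Y\setminus\{a,a'\}$. With $e=z-(a+w^s+v_t)$, we have
$$\operatorname{dist}(b_t,b_{t'})=(1+o(1))|D_te|.$$

- If $|t|\le N_*$, then $|D_te^c|\ge\rho_t\|e^c\|$ and $|D_te^{s}|\ge\Gamma^{-N_*}|e^{s}|\ge\rho_t|e^{s}|/S$, and likewise for $e^u$. So $|D_te|\ge c\rho_t\|e\|_*$, and (3) applies.
- If $N_*<t<H$, then $e=z-a-w^s$. The points $f^tz$ and $f^ta$ are distinct points of $Y$, so $|D_t(z-a)|_S\ge(1-o(1))r$. Also $|D_tw^s|_S\le\tau(N_*)\sigma\le r/4$. Hence $|D_te|\ge cr$.
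- If $-H<t<-N_*$, then $e=z-a'+w^u$. The same argument applies with $a'$ and $w^u$.

This proves (4).

Jumps occur only at $t\in\mathcal J=\{1-H,H\}\cup\{1,\dots,N\}$. Put $\ell_t=\rho_t\sigma$ for $1\le t\le N$, and $\ell_{1-H}=\ell_H=\chi r$. Every jump is at most $2\delta\ell_t$. For $1\le t\le N$ this follows from (2). The two end jumps are asymptotic to $|D_{1-H}w^u|$ and $|D_Hw^s|$, which are at most $\tau(H-1)S\sigma\le\delta\chi r$.

Since $b_H\in K\subset\omega(x)$, Lemma 4 applies. It gives $g\in\mathcal V$ with periodic orbit $P=(b_t)\subset V$. It also gives $t_0\in\mathcal J$ and a point $y$ on the forward $g$-orbit of $x$ with $\operatorname{dist}(y,b_{t_0})\le\sqrt\delta\,\ell_{t_0}$.

### Step 5. Capturing $x$

Put $q_k=b_{t_0+kT}$ for $k\in\mathbb Z$. Define weights by $R_0=\ell_{t_0}$ and
$$R_{k+1}=\lambda(q_k)R_k\quad(k\ge0),\qquad R_{k+1}=\lambda^+(q_k)R_k\quad(k<0).$$
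By (c) and $\lambda^+\ge2$, we have $R_k\le C_02^{-|k|}\ell_{t_0}=O(r)$. We claim that
$$s(q_k)\ge cR_k\qquad(k\in\mathbb Z).\tag{5}$$

The distance from $x$ to $P$ is bounded below, so only $\operatorname{sep}$ matters. If $t_0\in\{1-H,H\}$, use the last line of (4). Otherwise put $t=t_0+kT$.

- For $|t|\le N_*$, property (d) and induction give $R_k\le\rho_t\sigma$.
- For $N_*<|t|<H$, we have $R_k\le\beta(N_*)r\le r$.
- For $|t|\ge H$, we have $R_k\le\beta(H)r\le\chi r$.

In each case (4) gives (5).

The displacement of $y$ may point in the unstable direction, so we go back in time. Let $k\le0$ be the least integer such that
$$\operatorname{dist}(g^{iT}y,q_i)\le\sqrt\delta R_i\qquad\text{for all }k\le i\le0.$$
Whenever these inequalities hold, the points $g^ty$ with $(k-1)T\le t\le0$ are within $O(r)$ of $P$, so none of them is $x$. Therefore the least $k$ exists, and $g^{(k-1)T}y$ is still on the forward orbit of $x$.

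Put $b=q_{k-1}$ and $\tilde w=g^{(k-1)T}y\ominus b$. If $|\tilde w^u|>\eta|\tilde w|$, then (b) gives $|\tilde w|\le\sqrt\delta R_{k-1}$, contradicting the choice of $k$. So (a) gives condition (ii) of Proposition 7.

Next, $|\tilde w|\le\Gamma^T\sqrt\delta R_k\le2\Gamma^{2T}\sqrt\delta R_{k-1}$. Since $\lambda\le\lambda^+$, estimate (5) gives, for all $l\ge0$,
$$|\tilde w|\lambda_l(b)\le2\Gamma^{2T}\sqrt\delta\,R_{k-1+l}\le2\Gamma^{2T}c^{-1}\sqrt\delta\;s(g^{lT}b).$$
As $c$ and $T$ do not depend on $\delta$, this is (iii) if $\delta$ was chosen small enough. Condition (iv) follows from (c), since $n\to\infty$. Proposition 7 proves Theorem A. ∎

## 7. Proof of Theorem C

Now let $d=2$. We quote two results.

**Generic quasi-attractors** [MP, BC]. For generic $f$ and generic $x$, the set $\omega(x)$ is a *quasi-attractor*: a chain recurrence class with a basis of neighborhoods $V$ such that $f(\overline V)\subset V$. For generic $f$, a chain recurrence class containing a periodic orbit $P$ is its homoclinic class $H(P)$.

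**Pujals–Sambarino** [PS, Theorem B]. Let $g$ be $C^2$, and let $\Lambda\subset\Omega(g)$ be a compact invariant set with a dominated splitting. Suppose all its periodic points are hyperbolic saddles. Then $\Lambda$ is the union of a hyperbolic set and finitely many normally hyperbolic periodic circles carrying irrational rotations.

The following consequence is standard; compare [ABCD].

**Lemma 9.** *For generic $f$, every chain transitive compact invariant set with a dominated splitting is hyperbolic.*

*Proof.* Let $V$ be a finite union of closed balls from a countable base. Let $R_V(g)$ be the set of points lying on arbitrarily fine periodic pseudo-orbits inside $V$. It depends upper semicontinuously on $g$. Hence the conditions "$R_V(g)$ is dominated" and "$R_V(g)$ is hyperbolic" are open. By Baire's theorem, it suffices to show that the second is dense in the first.

Let $g$ be $C^2$ and Kupka–Smale, with $R_V(g)$ dominated. Sinks, sources and the circles above are attractors or repellers, so they are open in $R_V(g)$. Remove them. By [PS], all invariant measures on the compact remainder are carried by a hyperbolic set of saddle type. Since the remainder is dominated, it is itself hyperbolic.

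Sinks and sources cannot accumulate on this remainder, so there are finitely many. A small perturbation that makes the dynamics on the finitely many circles Morse–Smale makes $R_V$ hyperbolic. ∎

For a nonempty open set $W$, let $\mathcal O_W$ be the set of diffeomorphisms for which $W$ meets the basin of a hyperbolic attractor. This set is open. It suffices to prove that it is dense, and then intersect over a countable base.

Take a Kupka–Smale $f$ with the generic properties above, a neighborhood $\mathcal U$ of $f$, and $\varepsilon$ from Theorem B. Choose $x\in W$ such that $Q=\omega(x)$ is a quasi-attractor. If $Q$ is hyperbolic, it is locally maximal and transitive. It is then a hyperbolic attractor, and $f\in\mathcal O_W$.

So assume that $Q$ is not hyperbolic. It is infinite, and by Lemma 9 it has no dominated splitting. Write $\Phi(\nu)=\int\log|\det Df|\,d\nu$.

As in [AM, Po], $Q$ carries an ergodic measure $\mu$ with $\Phi(\mu)\le0$. Indeed, let $f(\overline V)\subset V$ and let $\nu_V$ be normalized area on $V$. Jensen's inequality gives $\int\log|\det Df^n|\,d\nu_V\le0$. So every limit of $\frac1n\sum_{t<n}f^t_*\nu_V$ is an invariant measure on $\overline V$ with $\Phi\le0$. Let $V$ shrink to $Q$, take a limit, and choose an ergodic component.

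If $\mu$ is non-atomic and its support has no dominated splitting, Theorem B gives $\mathcal U\cap\mathcal O_W\ne\emptyset$.

Otherwise $\operatorname{supp}\mu$ is hyperbolic, by Lemma 9 or by the Kupka–Smale property. By shadowing, $\mu$ is a limit of measures on periodic orbits in the same chain recurrence class. Thus $Q=H(P)$ for a saddle $P$ whose measure has $\Phi<\varepsilon$.

We finish with the Baire argument of Sigmund, as in [ABC]. Let $\mathcal M$ be the closure of the set of measures on periodic orbits homoclinically related to $P$. It is convex, by shadowing in horseshoes. The ergodic measures form a dense $G_\delta$ subset of $\mathcal M$. For each open set meeting $Q$, the measures giving it positive mass form an open subset, which is dense by convexity.

Hence some ergodic $\nu\in\mathcal M$ has support $Q$ and $\Phi(\nu)<\varepsilon$. It is non-atomic, and its support has no dominated splitting. Theorem B again gives $\mathcal U\cap\mathcal O_W\ne\emptyset$. ∎

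## References

- [A] A. Araujo, *Existência de atratores hiperbólicos para difeomorfismos de superfícies*, thesis, IMPA.
- [ABC] F. Abdenur, C. Bonatti, S. Crovisier, Nonuniform hyperbolicity for $C^1$-generic diffeomorphisms, *Israel J. Math.* 183 (2011).
- [ABCD] F. Abdenur, C. Bonatti, S. Crovisier, L. Díaz, Generic diffeomorphisms on compact surfaces, *Fund. Math.* 187 (2005).
- [AM] A. Arbieto, C. Morales, Some properties of surface diffeomorphisms, arXiv:1306.1585.
- [BB] J. Bochi, C. Bonatti, Perturbation of the Lyapunov spectra of periodic orbits, *Proc. London Math. Soc.* 105 (2012).
- [BC] C. Bonatti, S. Crovisier, Récurrence et généricité, *Invent. Math.* 158 (2004).
- [BD] C. Bonatti, L. Díaz, On maximal transitive sets of generic diffeomorphisms, *Publ. Math. IHÉS* 96 (2002).
- [BDV] C. Bonatti, L. Díaz, M. Viana, *Dynamics Beyond Uniform Hyperbolicity*, Springer, 2005.
- [BGV] C. Bonatti, N. Gourmelon, T. Vivier, Perturbations of the derivative along periodic orbits, *Ergodic Theory Dynam. Systems* 26 (2006).
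- [BLY] C. Bonatti, M. Li, D. Yang, On the existence of attractors, arXiv:0904.4393.
- [C] S. Crovisier, Perturbation de la dynamique de difféomorphismes en topologie $C^1$, *Astérisque* 354 (2013). Numbering as in arXiv:0912.2896.
- [F] J. Franks, Necessary conditions for stability of diffeomorphisms, *Trans. AMS* 158 (1971).
- [H] S. Hayashi, Connecting invariant manifolds and the solution of the $C^1$ stability and $\Omega$-stability conjectures for flows, *Ann. of Math.* 145 (1997).
- [M] R. Mañé, An ergodic closing lemma, *Ann. of Math.* 116 (1982).
- [Mi] V. Millionshchikov, A proof of the attainability of the central exponents of linear systems, *Siberian Math. J.* 10 (1969).
- [MP] C. Morales, M. J. Pacifico, Lyapunov stability of $\omega$-limit sets, *Discrete Contin. Dyn. Syst.* 8 (2002).
- [Po] R. Potrie, A proof of the existence of attractors, unpublished note; see also his thesis, arXiv:1207.1822.
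- [PP] J. Palis, C. Pugh, Fifty problems in dynamical systems, *Lecture Notes in Math.* 468 (1975).
- [PR] C. Pugh, C. Robinson, The $C^1$ closing lemma, including Hamiltonians, *Ergodic Theory Dynam. Systems* 3 (1983).
- [PS] E. Pujals, M. Sambarino, Homoclinic tangencies and hyperbolicity for surface diffeomorphisms, *Ann. of Math.* 151 (2000).
- [S] J. Selgrade, Isolated invariant sets for flows on vector bundles, *Trans. AMS* 203 (1975).
- [W1] L. Wen, A uniform $C^1$ connecting lemma, *Discrete Contin. Dyn. Syst.* 8 (2002).
- [W2] L. Wen, The selecting lemma of Liao, *Discrete Contin. Dyn. Syst.* 20 (2008).
- [Wa] X. Wang, Hyperbolicity versus weak periodic orbits inside homoclinic classes, arXiv:1504.03153.
- [Y] J. Yang, Lyapunov stable chain recurrent classes, arXiv:0712.0514.
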